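\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\rad}{{\rm rad}}
\renewcommand{\Re}{\operatorname{Re}}
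\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}

\title{\bf Rigidly moving knotted vortices with Lipschitz velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solutions of the three-dimensional incompressible Euler equations, with finite energy and Lipschitz velocity, whose vorticity fills a thin knotted solid torus, vanishes outside it, and is carried by a screw motion without change of form. Every torus knot occurs, as Kelvin predicted in 1875. So do iterated cables of any depth, which are not torus knots. These results follow from a general theorem that turns a non-degenerate symmetric choreography of planar point vortices, with non-zero strain, into a rigidly moving vortex link. The angle around the axis is treated as time, which leads to a time-periodic problem for well separated vortex cores. We require every vortex line to be closed, and this removes the small divisors. The resulting linearized operator is highly degenerate. We invert it by using the translation speed as a Lagrange multiplier and by computing a frequency shift of fourth order in the inverse separation.
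\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{General overview and informal result}

A vortex ring is a bounded region of rotating fluid that travels through irrotational fluid and keeps its form. Kelvin expected that a knotted ring could do the same. We study this question for the Euler equations
\begin{equation}\label{euler}
\pa_t u+(u\cdot\nabla)u+\nabla P=0,\qquad \dv u=0\qquad\text{in }\R\times\R^3 .
\end{equation}
We ask for three properties at once: the energy is finite, the vorticity $\omega=\curl u$ vanishes outside the knotted tube, and the velocity is Lipschitz. The last requirement excludes vortex sheets. It places the flow in a class where particle paths are well defined and the Cauchy problem has at most one solution. We prove that such flows exist for all torus knots and for infinitely many other knots.

\subsubsection{Knotted vortices}

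In \emph{Vortex statics} \cite{Kelvin}, Kelvin argued that a thin vortex wound on a torus in the form of a knot can move steadily, rotating about the axis of the torus while it translates along it. J.~J.~Thomson \cite{Thomson} studied linked rings of the same kind by formal expansions. Kida \cite{Kida} found exact knotted solutions of the localized induction model.

For the Euler equations, Enciso and Peralta-Salas \cite{EP1,EP2} realized every link type by vortex lines and by thin vortex tubes of steady solutions. Their solutions are analytic Beltrami fields. They have infinite energy, and the fluid outside the tubes is rotational. The version of Kelvin's problem in which the \emph{support} of the vorticity is knotted is recalled in the introduction of \cite{Abe}. As far as we know, the rigidly moving flows with bounded and compactly supported vorticity in the literature are axisymmetric, as in \cite{Abe,Fraenkel,Gavrilov}, or are disjoint superpositions of axisymmetric flows. Helical vortices and clusters of helices have also been constructed \cite{AMY,DDMW}. These have a continuous symmetry and infinite energy.

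\subsubsection{Periodic vortex patches and small divisors}

In the absence of a continuous symmetry, the boundary of the tube has to be an invariant torus of a three-dimensional vector field, and one expects small divisors. The planar counterpart of this difficulty is the construction of non-rigid time-periodic patches. Nash--Moser schemes have produced such patches, for Cantor sets of parameters, near the leapfrogging orbits \cite{HHM} and near the orbits of one vortex in a bounded domain \cite{HHR}. Leapfrogging coaxial rings were obtained in \cite{GHH}.

Our starting point is the work of Franzoi, Hmidi and Montalto \cite{FHM} on periodic motions near a well separated dipole. On a circular patch, the frequency of every boundary wave is an integer multiple of the frequency of the fluid particles, and the first mode has frequency zero. In \cite{FHM} the first mode is handled by treating the translation speed as a Lagrange multiplier, as was done for rigid pairs in \cite{HM}. The other resonances are broken by a sharp expansion of the spectrum: the distant companion lowers the particle frequency by an amount of fourth order in the inverse separation \cite[Section 6]{FHM}. For an ellipse in a uniform strain, this shift can already be read from \cite{MS}. We use both ideas. In \cite{FHM} the shift provides transversality for measure estimates. Here it provides a spectral gap.

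\subsubsection{Fields with closed lines}

In magnetohydrostatics, small divisors disappear when all field lines are closed. Lortz \cite{Lortz} enforced this by a reflection symmetry, which is not available for a chiral knot. Smooth non-symmetric equilibria inside solid tori have recently been found in \cite{GLT,Landreman}, and for arbitrary knot types in \cite{EPP}. In our problem the tube is a free boundary, across which the velocity must match a decaying potential flow. We impose the closing of the lines as part of the equation, and we let the distribution of vorticity in the core adjust to it.

\subsection{Main contributions}

We fix $\alpha\in(0,1)$. We write $\T=\R/2\pi\Z$, and $\D$ for the unit disc of $\C\simeq\R^2$.

\begin{defi}
Let $L\subset\R^3$ be a link. A \emph{rigid vortex of type $L$} is a divergence-free field $u\in L^2(\R^3)\cap W^{1,\infty}(\R^3)$ with the following properties.
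\begin{enumerate}
\item[(i)] The support of $\omega=\curl u$ is a closed tubular neighborhood, of class $C^{1,\alpha}$, of a link isotopic to $L$. On this set $\omega$ is of class $C^\alpha$ and has no zero.
\item[(ii)] There is a Killing field $V$ of $\R^3$ such that the push-forward of $u$ by the flow of $V$ solves \eqref{euler} for all $t\in\R$.
\end{enumerate}
\end{defi}

\subsubsection{From choreographies to vortex links}

Let $p\ge2$, and put $\tau_l=\tau+2\pi l/p$. A \emph{choreography} of $p$ vortices is a smooth map $z:\T\to\C$ with $z(\tau)\neq z(\tau_l)$ for $1\le l\le p-1$, such that
\begin{equation}\label{chor}
z'(\tau)=i\sum_{l=1}^{p-1}\frac1{\overline{z(\tau)-z(\tau_l)}},\qquad z(-\tau)=\overline{z(\tau)} .
\end{equation}
The points $z(\tau_0),\dots,z(\tau_{p-1})$ then move as $p$ point vortices of circulation $2\pi$. The \emph{strain} and the linearized operator of the choreography are
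\begin{equation}\label{SP}
S(\tau)=\sum_{l=1}^{p-1}\frac1{(z(\tau)-z(\tau_l))^2},\qquad
\cP b=b'+i\sum_{l=1}^{p-1}\overline{\left(\frac{b(\tau)-b(\tau_l)}{(z(\tau)-z(\tau_l))^2}\right)} .
\end{equation}
We call $z$ \emph{non-degenerate} if the only solutions $b\in C^1(\T;\C)$ of $\cP b=0$ with $b(-\tau)=\overline{b(\tau)}$ are the real constants.

To close the braid of $z$ around an axis, we use the positively oriented frame
\[
\bn(\phi)=(\cos\phi,0,\sin\phi),\qquad \be=(0,1,0),\qquad \bt(\phi)=\bn'(\phi).
\]
For $R>0$ and an integer $q\ge1$ we set
\[
\Xi(\phi,\zeta)=(R+\Re\zeta)\,\bn(\phi)+\Im\zeta\;\be,\qquad
\Lambda=\{(\tau,\phi)\in\T^2:\ p\tau=q\phi\}.
\]
For $R>\max|z|$, the set $L_q(z)=\{\Xi(\phi,z(\tau)):(\tau,\phi)\in\Lambda\}$ is a closed braid with $p$ strands and $\gcd(p,q)$ components. Its type does not depend on $R$. We denote by $\varrho$ the distance to the axis $\R\be$.

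\begin{theo}\label{thm1}
Let $z$ be a non-degenerate choreography with $S\not\equiv0$, and let $q\ge1$. There are $N_0$ and $C$ such that, for every integer $N\ge N_0$ and every $R\ge R_0(N)$, there is a rigid vortex of type $L_q(z)$ with
\[
V=-\tfrac pq\,\varrho\,\bt+c\,\be\qquad\text{for some }c\in\R .
\]
Its vorticity is supported in $\{\Xi(\phi,Z(\tau,a)):(\tau,\phi)\in\Lambda,\ a\in\overline\D\}$, where
\[
\sup_{\tau\in\T}\big\|Z(\tau,a)-\sqrt N z(\tau)-e^{iN\tau}a\big\|_{C^{1,\alpha}(\overline\D)}\le \frac CN ,
\]
and $|\omega-2N\bt|\le C/N$ on this set. All the vortex lines are closed, and they are streamlines of $u-V$.
\end{theo}

\subsubsection{Kelvin's knots and their cables}

We verify the hypotheses of Theorem \ref{thm1} for rotating polygons, and for choreographies obtained by repeatedly splitting each vortex into a close pair. This gives the following unconditional statement.

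\begin{theo}\label{thm2}
{\rm(i)} There is a rigid vortex of type $L$ for every torus knot or torus link $L=T(p,q)$ with $p,q\ge2$ and $(p,q)\neq(5,5)$, and for its mirror image. In particular, every nontrivial torus knot occurs.

{\rm(ii)} Let $L$ be a nontrivial torus knot and let $n\ge1$. Infinitely many knot types obtained from $L$ by $n$ successive two-strand cablings are types of rigid vortices. None of them is a torus knot.
\end{theo}

\begin{rem}
We comment on the scope of these results.
\begin{enumerate}
\item[(i)] The knot carries all the vorticity. There is no auxiliary vortex, no background flow and no wall.
\item[(ii)] No Cantor set appears: every large $R$ is allowed. After dividing lengths by $R$, the link lies near the unit circle, the strands are at distance of order $\sqrt N/R$ from each other, and the cores have radius about $1/R$. The interaction between strands dominates the self-induction, so this is the regime of \cite{Thomson} and not that of \cite{Kida}.
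\item[(iii)] As for a vortex patch, the vorticity jumps across the boundary of the tube. We do not obtain continuous vorticity, and we make no claim about stability.
\item[(iv)] We do not realize all knot types. The link $T(5,5)$ is left out because the regular pentagon has zero strain.
\end{enumerate}
\end{rem}

\subsection{Scheme of the proof of Theorem \ref{thm1}}

\paragraph{The angle as time.} In Section \ref{s2} the vortex is described as a bundle of closed filaments labelled by $a\in\overline\D$. It moves rigidly if each filament is tangent to $u-V$. This is an equation for the map $Z(\tau,a)$. As $R\to\infty$ it becomes the Lagrangian form of the planar Euler equations, with $\tau$ as time. A similar reduction is familiar for slender plasmas \cite{Strauss}. The filaments are closed because $Z$ is periodic, so we need planar flows in which all the particles of the cores have a common period.

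\paragraph{Two multipliers.} The speed $c$ compensates the degeneracy due to translations. A second multiplier, a function $\beta(a)$, compensates the degeneracy due to incompressibility. We show that $\beta$ vanishes at every solution.

\paragraph{The resonant waves.} On a disc whose particles turn with frequency $N$, all the boundary waves have frequency $\pm N$ in Lagrangian labels. Since $N$ is an integer, the linearized periodic problem has an infinite-dimensional kernel. In Section \ref{s4} we construct accurate approximate solutions. We find that half of their vorticity is $N+\kappa$, up to a smaller error, where $\kappa$ is $2/N$ times the mean of $|S|^2$. In Section \ref{s5} we show that this detunes all the waves with azimuthal number $|j|\ge2$ by the same amount $\kappa$. The result is a right inverse of norm $O(N)$ which loses no derivatives.

\paragraph{Conclusion.} In Section \ref{s6} we fix $N$, take $R$ large and apply Schauder's fixed point theorem. Theorem \ref{thm2} is proved in Section \ref{s7}.

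\section{Reformulation for a bundle of closed filaments}\label{s2}

In this section we derive the equation for $Z$ and show that its solutions give Euler flows. We fix $z$, $p$, $q$ as in Theorem \ref{thm1}, and we put
\[
\lambda=q/p,\qquad \delta=N^{-1/2},\qquad Z^\circ(\tau,a)=\delta^{-1}z(\tau)+e^{iN\tau}a .
\]
The symbols $D$ and $\nabla$ refer to the variable $a$, and $\nabla^\perp=i\nabla$.

\subsection{Vorticity and velocity}

Let $Z\in C^1(\T\times\overline\D;\C)$ satisfy $|Z-Z^\circ|\le\frac14$ and $|DZ-DZ^\circ|\le\frac14$. For large $N$, the maps $Z(\tau_l,\cdot)$, $0\le l\le p-1$, are embeddings with disjoint images. Hence, for $R\ge2\max|Z|$, the map
\[
X(\tau,\phi,a)=\Xi(\phi,Z(\tau,a))
\]
embeds $\Lambda\times\overline\D$ in $\R^3$. We read complex numbers as vectors in the frame $(\bn,\be)$. The derivative of $X$ along $\Lambda$ with respect to $\phi$ is then $X'=\lambda\pa_\tau Z+\varrho\,\bt$. We define $\omega$ by
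\begin{equation}\label{omega}
\int_{\R^3}\omega\cdot\Phi\,dx=2N\int_\D\int_\Lambda\Phi(X)\cdot X'\,d\phi\,da,\qquad \Phi\in C_c^\infty(\R^3;\R^3).
\end{equation}
This field is divergence-free, because the filaments are closed. It vanishes outside the image of $X$, and
\begin{equation}\label{omega2}
\omega\circ X=\frac{2N}{\det DZ}\Big(\bt+\frac\lambda\varrho\,\pa_\tau Z\Big).
\end{equation}
Let $u$ be given by the Biot--Savart law. It is continuous and divergence-free, $\curl u=\omega$, and $u\in L^2(\R^3)$.

Let $u_1,u_2,u_3$ be the components of $u\circ X$ in the frame $(\bn,\be,\bt)$. Given $(\tau,\phi)\in\Lambda$, the points of $\Lambda$ are $(\tau_l+\lambda s/R,\phi+s/R)$ with $|s|\le\pi R$ and $0\le l\le p-1$. After a rotation about the axis we find
\begin{equation}\label{BS}
(u_1,u_2,u_3)(\tau,a)=\frac N{2\pi}\sum_{l=0}^{p-1}\int_{-\pi R}^{\pi R}\int_\D
\frac{\pa_sX_l(a',s)\times\big(X_0(a,0)-X_l(a',s)\big)}{|X_0(a,0)-X_l(a',s)|^3}\,da'\,ds,
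\end{equation}
where
\[
X_l(a,s)=\Xi\big(s/R,\,Z(\tau_l+\lambda s/R,a)\big)-R\,\bn(0).
\]
In particular, the components $u_j$ do not depend on $\phi$.

\subsection{The equation and its multipliers}

Set
\[
\cU_R(Z)=u_1+iu_2-\frac{\lambda u_3}{R+\Re Z}\,\pa_\tau Z .
\]
We shall solve
\begin{equation}\label{main}
\pa_\tau Z-\cU_R(Z)+e^{iN\tau}\nabla\beta(a)+ic=0 .
\end{equation}
The unknowns are $Z$, a number $c\in\R$, and a real function $\beta\in C^1(\overline\D)$ vanishing on $\pa\D$.

\begin{lem}\label{reduction}
If \eqref{main} holds, then $\beta=0$. Moreover, with $V=-\lambda^{-1}\varrho\,\bt+c\,\be$, the push-forward of $u$ by the flow of $V$ solves \eqref{euler}.
\end{lem}

\begin{proof}
Equation \eqref{main} says that
\begin{equation}\label{rel}
(u-V)\circ X=\Big(\frac1\lambda+\frac{u_3}\varrho\Big)X'+e^{iN\tau}\nabla\beta .
\end{equation}
Define $B$ by $B\circ X=\beta(a)$ in the tube and $B=0$ outside. This function is Lipschitz, compactly supported and constant along the filaments. Since $|DZ-e^{iN\tau}|\le\frac14$, we have in the tube
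\[
(u-V)\cdot\nabla_xB=\nabla\beta\cdot(DZ)^{-1}\big(e^{iN\tau}\nabla\beta\big)\ge\tfrac12|\nabla\beta|^2 .
\]
The integral of the left side is zero, because $u-V$ is divergence-free. Thus $\beta=0$, and \eqref{rel} gives $\omega\times(u-V)=0$ in $\R^3$.

For a Killing field one has $[V,u]=\nabla_x(V\cdot u)+\omega\times V$. The transported field satisfies $\pa_tu=-[V,u]$, and therefore
\[
\pa_tu+(u\cdot\nabla_x)u=\omega\times(u-V)+\nabla_x\big(\tfrac12|u|^2-V\cdot u\big).
\]
This is \eqref{euler} with $P=V\cdot u-\frac12|u|^2$.
\end{proof}

As $R\to\infty$, the maps $X_l$ tend to $X_l^\infty(a,s)=(Z(\tau_l,a),s)$. If we insert $X_l^\infty$ in \eqref{BS} and integrate over $s\in\R$, we obtain $u_3=0$ and $u_1+iu_2=\cU(Z)$, where
\begin{equation}\label{planar}
\cU(Z)(\tau,a)=\frac{iN}\pi\sum_{l=0}^{p-1}\int_\D\frac{da'}{\overline{Z(\tau,a)-Z(\tau_l,a')}} .
\end{equation}
This is the planar velocity induced by $p$ cores with vorticity $2N/\det DZ$.

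\section{Functional setting and regularity estimates}\label{s3}

We now introduce the function spaces, linearize $\cU$, and compare $\cU_R$ with $\cU$. The constants implied by $\lesssim$ and $O(\cdot)$ are independent of $N$ and $R$. Constants that may depend on $N$, but not on $R$, are written $C_N$. The mean in $\tau$ is $\langle\cdot\rangle$. The polar angle in $\D$ is $\theta$, and the mean in $\theta$ is $(\cdot)^\rad$.

\subsection{Function spaces and reversibility}

Let $\mathcal C^k$ be the space of continuous functions on $\T\times\overline\D$ for which
\[
\|f\|_k=\sup_\tau\|f(\tau,\cdot)\|_{C^{k,\alpha}(\overline\D)}
\]
is finite. We write $\Lip(f)$ for the Lipschitz constant of $f$ with respect to $\tau$, uniformly in $a$.

A complex function is \emph{reversible} if $f(-\tau,\bar a)=\overline{f(\tau,a)}$, and \emph{anti-reversible} if $f(-\tau,\bar a)=-\overline{f(\tau,a)}$. For real functions we say \emph{even} and \emph{odd}. If $Z$ is reversible, then the rotation ${\rm diag}(1,-1,-1)$ maps $\omega$ to $-\omega$, and so $u$ to $-u$. It follows that $\cU_R(Z)$ is anti-reversible. The same holds for $\cU(Z)$.

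Let $\mathcal Y$ be the space of anti-reversible elements of $\mathcal C^1$. Let $\mathcal X$ be the space of triples $(\xi,\beta,c)$, where $\xi$ is reversible with $\xi,\pa_\tau\xi\in\mathcal C^1$, the function $\beta\in C^{2,\alpha}(\overline\D)$ is odd and vanishes on $\pa\D$, and $c\in\R$. Its norm is
\[
\|(\xi,\beta,c)\|_{\mathcal X}=\|\xi\|_1+N^{-1}\|\pa_\tau\xi\|_1+\|\beta\|_2+|c| .
\]

Every vector field $\eta\in\mathcal C^1$ can be written uniquely as
\begin{equation}\label{hodge}
\eta=\nabla g+\nabla^\perp\chi+\nabla^\perp h,\qquad g=\chi=0\text{ on }\pa\D,\qquad \Delta h=0,\quad h(\tau,0)=0 .
\end{equation}
The Schauder estimates give $\|g\|_2+\|\chi\|_2+\|h\|_2\lesssim\|\eta\|_1$. The field $\eta$ is reversible exactly when $g$ is even and $\chi$, $h$ are odd. For anti-reversible fields the parities are exchanged. We identify a harmonic function with its boundary values. The Hilbert transform $\cH e^{ij\theta}=i\sgn(j)e^{ij\theta}$ is bounded for the norm $\|\cdot\|_2$.

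The next lemma explains the role of the speed.

\begin{lem}\label{speed}
The map $(b,c)\mapsto\cP b+ic$ is an isomorphism from
\[
\{b\in C^1(\T)\text{ reversible},\ \langle b\rangle=0\}\times\R
\]
onto the anti-reversible functions in $C(\T)$.
\end{lem}

\begin{proof}
The derivative has index zero from reversible to anti-reversible functions, and $\cP$ is a compact perturbation of it. By non-degeneracy, the range of $\cP$ has codimension one. In $\langle\cP b\rangle$, the term $l$ is the opposite of the term $p-l$, so $\langle\cP b\rangle=0$. The mean of an anti-reversible function is purely imaginary, and the claim follows.
\end{proof}

\subsection{Singular integrals in Lagrangian variables}

The smoothness of the Biot--Savart law in Lagrangian variables is classical, see \cite[Chapter 4]{MB}. We need a version for domains with boundary. Let $E$ be the fundamental solution of $\Delta$ in $\R^n$, where $n=2$ or $3$. We use the following property of volume potentials \cite{Miranda}.

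\smallskip
\noindent(P) \emph{Let $O$ be a smooth bounded open set and let $k\ge1$. The map $f\mapsto E*(f\mathbf 1_O)$ is bounded from $C^{k-1,\alpha}(\overline O)$ to $C^{k+1,\alpha}(\overline O)$, and to $C^{k+1,\alpha}(\overline B\setminus O)$ for every open ball $B\supset\overline O$.}

\begin{lem}\label{analytic}
Let $O\subset\R^n$ be a smooth bounded convex domain and let $k\ge1$. For $X$ close to the identity, set
\[
T_Xg(y)=\int_O\nabla E\big(X(y)-X(y')\big)g(y')\,dy' .
\]
On a ball of $C^{k,\alpha}(\overline O;\R^n)$ centered at the identity, $X\mapsto T_X$ is an analytic map, with bounded derivatives, into the space of bounded operators from $C^{k-1,\alpha}(\overline O)$ to $C^{k,\alpha}(\overline O;\R^n)$. Moreover, $x\mapsto\int_O\nabla E(x-X(y'))g(y')\,dy'$ is Lipschitz on $\R^n$.
\end{lem}

\begin{proof}
Fix an open ball $B\supset\overline O$. Applying a linear extension operator to $X-{\rm id}$, we extend $X$ to a diffeomorphism of $\R^n$ equal to the identity outside a fixed compact subset of $B$. For $1\le m\le n$ and $y\in\R^n$, let
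\[
U(y)=\int_O\pa_mE\big(X(y)-X(y')\big)g(y')\,dy' .
\]
Then $U\in H^1_{\rm loc}$ and $U$ tends to zero at infinity. A change of variables in the weak form of the Poisson equation gives
\[
\dv(A\nabla U)=\dv F_0,\qquad A=(\det DX)\,DX^{-1}DX^{-T},\qquad F_0=g\mathbf 1_O\,DX^{-1}e_m .
\]
Put $F=F_0-(A-I)\nabla U$ and $\mathcal QF=\nabla\dv(E*F)$. Then $U=\dv(E*F)$, and
\[
F+(A-I)\mathcal QF=F_0 .
\]
The operator $\mathcal Q$ is bounded on $L^2(B)$. By (P), applied to $O$ and to $B\setminus\overline O$, it is also bounded on $C^{k-1,\alpha}(\overline O)\oplus C^{k-1,\alpha}(\overline B\setminus O)$. Hence $F$ is given by a Neumann series that converges in both spaces. Since $A$ and $F_0$ are analytic in $X$, both assertions follow.
\end{proof}

We apply this lemma to $O=\D$, and to a fixed smooth convex domain $O_3$ with
\[
\D\times(-1,1)\subset O_3\subset\D\times(-2,2).
\]
Rigid motions of $X$ only rotate $T_Xg$. We fix $r\in(0,\frac14]$ much smaller than the radii given by the lemma for these two domains and $k=1$. We call $Z$ \emph{admissible} if it is reversible and
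\[
\|Z-Z^\circ\|_1\le r,\qquad \|\pa_\tau Z\|_1\le N^2 .
\]

\subsection{Linearization of the planar operator}

For a smooth admissible $Z$ and $\eta\in\mathcal C^1$, define
\begin{equation}\label{Psi}
\Psi[\eta](\tau,a)=\frac1\pi\sum_{l=0}^{p-1}\int_\D\eta(\tau_l,a')\cdot\nabla_{a'}\log|Z(\tau,a)-Z(\tau_l,a')|\,da' .
\end{equation}
Only the gradient of $\Psi[\eta]$ will matter, and we always subtract its mean over $\pa\D$.

\begin{lem}\label{linearization}
Let $Z$ be smooth and admissible, and let $J=\det DZ$. For $\|\xi\|_1\le r$ we have
\begin{equation}\label{quadratic}
\|d\cU(Z)\xi\|_1\lesssim N\|\xi\|_1,\qquad
\|\cU(Z+\xi)-\cU(Z)-d\cU(Z)\xi\|_1\lesssim N\|\xi\|_1^2 .
\end{equation}
Moreover,
\begin{equation}\label{lin}
d\cU(Z)[DZ\,\eta]=D\big(\cU(Z)\big)\eta+NJ^{-1}DZ\,\nabla^\perp\Psi[\eta].
\end{equation}
\end{lem}

\begin{proof}
For the term $l=0$ of \eqref{planar}, the bounds follow from Lemma \ref{analytic}. The other terms have smooth kernels, since the cores are at distance of order $\delta^{-1}$.

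Let $k(x)=\frac N\pi\nabla_x^\perp\log|x|$, and let a prime denote evaluation at $(\tau_l,a')$. Then $d\cU(Z)\xi=\sum_l\int_\D Dk(Z-Z')(\xi-\xi')\,da'$. This is the value at $x=Z(\tau,a)$ of
\[
\sum_{m=1}^2\pa_{x_m}\sum_l\int_\D k(x-Z')\,\big(\xi_m(\tau,a)-\xi_m'\big)\,da',
\]
because the density vanishes at the singular point. Take $\xi=DZ\,\eta$. The part containing $\xi_m(\tau,a)$ is $D(\cU(Z))\eta$. The other part is $\nabla_x^\perp\psi$, where $\psi\circ Z=N\Psi[\eta]$. Finally, $(\nabla_x^\perp\psi)\circ Z=J^{-1}DZ\,\nabla^\perp(\psi\circ Z)$.
\end{proof}

An integration by parts in \eqref{Psi} gives, for $\chi$ and $h$ as in \eqref{hodge},
\begin{equation}\label{boundary}
\Psi[\nabla^\perp\chi]=0,\qquad
\Psi[\nabla^\perp h]=-\frac1\pi\sum_l\int_\T\log|Z(\tau,a)-Z(\tau_l,e^{i\theta'})|\,\pa_\theta h(\tau_l,\theta')\,d\theta' .
\end{equation}
Let $\Psi_0$ be the operator of a single round core, that is, the term $l=0$ of \eqref{Psi} for $Z=a$. Green's formula and the Fourier series of the logarithm give
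\begin{equation}\label{Psi0}
\Psi_0[\nabla g+\nabla^\perp\chi+\nabla^\perp h]=-2g+\cH h .
\end{equation}

\subsection{The limit of large radius}

\begin{lem}\label{limit}
Fix a large $N$. There is $\epsilon_N(R)$, tending to zero as $R\to\infty$, such that for large $R$ every admissible $Z$ with $\Lip(\pa_\tau Z)\le R$ satisfies
\[
\|\cU_R(Z)-\cU(Z)\|_1+\|u_3\|_1\le\epsilon_N(R),\qquad \Lip(\cU_R(Z))\le C_N .
\]
The corresponding velocity $u$ is Lipschitz on $\R^3$.
\end{lem}

\begin{proof}
Put $d_l=X_0(a,0)-X_l(a',s)$. In cylindrical coordinates,
\[
|d_l|^2=|Z(\tau,a)-Z(\tau_l+\lambda s/R,a')|^2+4\varrho\varrho'\sin^2(s/2R),
\]
and the last term is at least $s^2/\pi^2$. Since $|\pa_\tau Z|\le N^2$, we get for large $R$
\begin{equation}\label{chord}
|d_0|\gtrsim|a-a'|+|s|,\qquad |d_l|\gtrsim1+|s|\quad(l\ge1).
\end{equation}

Let $\sigma(s)$ be a smooth cut-off, supported in $(-1,1)$ and equal to one near zero. First consider the part of \eqref{BS} with $l=0$ and weight $\sigma$. We have
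\[
\|X_0-X_0^\infty\|_{C^{1,\alpha}(\overline O_3)}\le C_N/R .
\]
Indeed, $Z(\tau+\lambda s/R,\cdot)$ is Lipschitz in $s$, with values in $C^{1,\alpha}(\overline\D)$ and constant $C_N/R$. Also, $R^{-1}\pa_\tau Z(\tau+\lambda s/R,a)$ has Lipschitz norm at most $C_N/R$ in $(a,s)$. Up to a rigid motion, $X_0^\infty$ is close to the identity. We apply Lemma \ref{analytic}, with the components of $\sigma\,\pa_sX_0$ as densities. It shows that this part differs from its limit by at most $C_N/R$ in $C^{1,\alpha}(\overline\D)$.

In the rest of \eqref{BS} the kernel is not singular. By \eqref{chord}, the integrand has norm at most $C_N(1+|s|)^{-2}$ in $C^{1,\alpha}(\overline\D)$, and so does its limit. On each bounded interval of $s$ it converges in this norm, uniformly in $\tau$, $a'$ and $Z$. This proves the first estimate.

For the second one, the assumptions and \eqref{chord} give $|\pa_\tau d_l|\le C_N|d_l|$ and $\Lip(\pa_sX_l)\le C_N$. The $\tau$-derivative of the integrand in \eqref{BS} is therefore bounded by $C_N|d_l|^{-2}$, whose integral is at most $C_N$. In addition, $\Lip(\pa_\tau Z/\varrho)\le C_N$.

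Finally, a partition of unity on $\Lambda$ writes $u$ as a finite sum of integrals to which the last assertion of Lemma \ref{analytic} applies.
\end{proof}

\section{Approximate planar cores and asymptotics}\label{s4}

Here we solve the planar equation up to a small error and compute the frequency shift. For functions of $(\tau,w)\in\T\times\overline\D$, the symbol $O(\delta^k)$ denotes a bound in $C^m(\T\times\overline\D)$ for every fixed $m$. We set
\begin{equation}\label{kappa}
\kappa=2\delta^2\langle|S|^2\rangle>0,\qquad \nu=N+\kappa .
\end{equation}

\begin{pro}\label{approx}
For large $N$ there are $c_*\in\R$ and a smooth reversible map
\[
Z_*(\tau,a)=\delta^{-1}z(\tau)+Y_*(\tau,e^{iN\tau}a)
\]
such that
\begin{gather}
Y_*(\tau,w)=\rho(\tau)w+\delta^2\,\overline{S(\tau)w}+O(\delta^3),\qquad \rho=1+O(\delta^2),\label{shape}\\
\|\pa_\tau Z_*-\cU(Z_*)+ic_*\|_2\lesssim N^{-5},\label{residual}\\
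\|N/\det DZ_*-\nu\|_1\lesssim\delta^3 .\label{shift}
\end{gather}
\end{pro}

\begin{proof}
\textsc{Step I. The expansion.} We treat $\delta$ as a small real parameter. We first allow the particles to turn with frequency $N(1+\varpi)$, where $\varpi(\tau,w)$ is real, even, radial in $w$, and $\langle\varpi\rangle=0$. The planar equation, divided by $N$, has the residual
\begin{align*}
\cR={}&\delta z'+\delta^2(\pa_\tau Y+ic)+(1+\varpi)\pa_\theta Y-\frac i\pi\int_\D\frac{dw'}{\overline{Y(\tau,w)-Y(\tau,w')}}\\
&-\frac{i\delta}\pi\sum_{l=1}^{p-1}\int_\D\frac{dw'}{\overline{z(\tau)-z(\tau_l)+\delta\big(Y(\tau,w)-Y(\tau_l,w')\big)}} .
\end{align*}
We take $Y$, $\varpi$, $c$ polynomial in $\delta$ with smooth coefficients, and $Y$ reversible. By Lemma \ref{analytic}, $\cR$ has a Taylor expansion in $\delta$ with smooth coefficients. We write $J=\det DY$, and we also keep track of
\[
\mathcal M=\frac1{\pi\delta^2}\int_\D\cR\,dw,\qquad \mathcal J=J^\rad-\langle J^\rad\rangle .
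\]
The term $(1+\varpi)\pa_\theta Y$ and the self-induced term both have zero integral over $\D$, so they do not contribute to $\mathcal M$.

By \eqref{lin}, the derivative of $\cR$ with respect to $Y$, at $\delta=0$, $Y=w$, $\varpi=0$, is
\[
\cL_0\xi=\pa_\theta\xi-i\xi-\nabla^\perp\Psi_0[\xi].
\]
In the decomposition \eqref{hodge}, formula \eqref{Psi0} gives
\begin{equation}\label{L0}
\cL_0(g,\chi,h)=\big(\pa_\theta g,\ \pa_\theta\chi+2g,\ (\pa_\theta-\cH)h\big).
\end{equation}
In particular $\cL_0(\overline{Sw})=-i\,\overline{Sw}$.

We claim that for every $k\ge3$ one can achieve
\begin{equation}\label{induction}
\cR=O(\delta^k),\qquad \mathcal M=O(\delta^k),\qquad \mathcal J=O(\delta^k).
\end{equation}
For $k=3$ take $Y=w+\delta^2\overline{Sw}$, $\varpi=0$ and $c=0$. The terms of order $\delta$ in $\cR$ cancel by \eqref{chor}. The coefficient of $\delta^2$ is $\cL_0(\overline{Sw})+i\,\overline{Sw}=0$. The integral of $(Y(\tau,w)-Y(\tau_l,w'))^m$ over $\D\times\D$ is zero for $m=1$ and $O(\delta^2)$ for $m\ge2$, which gives $\mathcal M=O(\delta^3)$. Finally, $J=1-\delta^4|S|^2$.

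Assume \eqref{induction}, and let $f$, $\mathcal M_k$, $\mathcal J_k$ be the coefficients of $\delta^k$ in $\cR$, $\mathcal M$, $\mathcal J$. Write $f=(f_1,f_2,f_3)$ in the decomposition \eqref{hodge}. Two compatibility conditions hold. First, $\int_\D\cR=O(\delta^{k+2})$, so $f$ has zero integral and $f_3$ has no Fourier modes $\pm1$. Second, the planar velocity is divergence-free. Hence the flux of $\cR$ through the curve $Y(\tau,\{|w|=s\})$ equals $\delta^2\pa_\tau\int_{|w|<s}J$, which is $O(\delta^{k+2})$. So $f$ has zero flux through each circle $|w|=s$, and $f_1^\rad=0$.

Now add $\delta^k(\xi,\varpi_k,c_k)$ to $(Y,\varpi,c)$. Write $\xi=(g,\chi,h)$, and let $b(\tau)$ be the mean of $\xi$ over $\D$. Write also $i\varpi_kw=\nabla^\perp\gamma$, where $\gamma$ is radial and vanishes on $\pa\D$. Then \eqref{induction} holds with $k+1$, and $\langle\varpi_k\rangle=0$, provided that
\begin{gather*}
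\pa_\theta g=-f_1,\qquad \pa_\theta\chi+2g+\gamma=-f_2,\qquad (\pa_\theta-\cH)h=-f_3,\\
\cP b+ic_k=-\mathcal M_k,\qquad \Delta\big(g^\rad-\langle g^\rad\rangle\big)=-\mathcal J_k,\qquad \langle\gamma\rangle=0 .
\end{gather*}
The third equation determines the modes $|j|\ge2$ of $h$. The modes $\pm1$ are encoded by $b$, which is found together with $c_k$ from Lemma \ref{speed}. The first equation determines $g-g^\rad$, and the fifth determines $g^\rad-\langle g^\rad\rangle$. We choose
\[
\langle g^\rad\rangle=-\tfrac12\langle f_2^\rad\rangle,\qquad \gamma=-f_2^\rad-2g^\rad .
\]
Then $\langle\gamma\rangle=0$, and the second equation has a unique solution with $\chi^\rad=0$. All these operations preserve smoothness and the symmetries. This proves the claim.

We stop at $k=12$. By construction,
\[
Y=w+\delta^2\overline{Sw}+O(\delta^3),\qquad \varpi=O(\delta^3),\qquad J=1+O(\delta^3).
\]

\smallskip
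\textsc{Step II. The frequency shift.} The circulation of the planar velocity, divided by $N$, along the curve $Y(\tau,\{|w|=s\})$ is $2\pi s^2$. Therefore
\begin{equation}\label{circ}
|w|^2=\big[(1+\varpi)|\pa_\theta Y|^2+(\delta^2\pa_\tau Y-\cR)\cdot\pa_\theta Y\big]^\rad .
\end{equation}
The second term contributes $O(\delta^5)$, because $\overline{S'w}\cdot(iw)$ has zero angular mean.

Write $Y=\sum_jY_j(\tau,s)e^{ij\theta}$ for $|w|=s$. The area enclosed by the curve is $\pi\sum_jj|Y_j|^2$. We denote it by $\pi s^2A$, so that $A$ is the mean of $J$ over the disc $\{|w|<s\}$. The mode $j=1$ does not contribute to $\sum_jj(j-1)|Y_j|^2$, and hence
\[
\big[|\pa_\theta Y|^2\big]^\rad=s^2A+\sum_jj(j-1)|Y_j|^2=s^2\big(A+2\delta^4|S|^2\big)+O(\delta^5).
\]
The remainders here and in \eqref{circ} are smooth radial functions that vanish at the origin, so we may divide by $s^2$. Since $A-1$ and $\varpi$ are $O(\delta^3)$, we obtain
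\[
A+\varpi+2\delta^4|S|^2=1+O(\delta^5).
\]
Now $A-\langle A\rangle=O(\delta^{12})$ and $\langle\varpi\rangle=0$. It follows that
\begin{equation}\label{Avarpi}
A=1-2\delta^4\langle|S|^2\rangle+O(\delta^5),\qquad
\varpi=-2\delta^4\big(|S|^2-\langle|S|^2\rangle\big)+O(\delta^5).
\end{equation}
The function $J^\rad=A+\frac s2\pa_sA$ has the same expansion as $A$. Both the planar velocity and the field $(1+\varpi)\pa_\theta$ are divergence-free, so Liouville's formula gives
\[
\delta^2\pa_\tau J+(1+\varpi)\pa_\theta J=O(\delta^{12}).
\]
Thus $\pa_\theta J=O(\delta^5)$, and
\begin{equation}\label{J}
J=1-2\delta^4\langle|S|^2\rangle+O(\delta^5).
\end{equation}

\smallskip
\textsc{Step III. Removal of $\varpi$.} The function $\vartheta=\delta^{-2}\int_0^\tau\varpi$ is periodic and odd in $\tau$, and radial in $w$. By \eqref{Avarpi}, it has the form $\delta^2\vartheta_0(\tau)+O(\delta^3)$. We put
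\[
Y_*(\tau,w)=Y(\tau,e^{i\vartheta}w),\qquad \rho=e^{i\delta^2\vartheta_0},\qquad c_*=c .
\]
Then \eqref{shape} holds. The map $w\mapsto e^{i\vartheta}w$ preserves area. Hence the function in \eqref{residual} is $N\cR$, and $\det DZ_*$ is $J$, both evaluated at $(\tau,e^{i\vartheta+iN\tau}a)$. Now \eqref{residual} follows from $\cR=O(\delta^{12})$, and \eqref{shift} follows from \eqref{J}.
\end{proof}

\section{Right inverse of the linearized operator}\label{s5}

This section contains the linear analysis. We consider the operator
\[
\cL(\xi,\beta,c)=\pa_\tau\xi-d\cU(Z_*)\xi+e^{iN\tau}\nabla\beta+ic,
\]
which maps $\mathcal X$ to $\mathcal Y$.

\begin{pro}\label{inverse}
For large $N$, the operator $\cL$ has a linear right inverse $\cG$ with $\|\cG f\|_{\mathcal X}\lesssim N\|f\|_1$. It is defined by formulas that do not depend on $\alpha$.
\end{pro}

From now on, $\Psi$ is the operator \eqref{Psi} for $Z=Z_*$. We first expand $\Psi$, then solve the equation on the boundary of the core, and finally treat the interior.

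\subsection{Expansion of the kernels}

Put $s_l=(z(\tau)-z(\tau_l))^{-2}$ for $l\ge1$, and $s_0=-S$. With this notation,
\begin{equation}\label{Psl}
\cP b=b'-i\sum_{l=0}^{p-1}\overline{s_l\,b(\tau_l)} .
\end{equation}
We use the variables $w=e^{iN\tau}a$ and $w'=e^{iN\tau_l}a'$. For $l\ge1$, the logarithm in \eqref{Psi} equals, up to a function of $\tau$,
\begin{equation}\label{far}
\Re\log(1+\delta x_l),\qquad x_l=\frac{Y_*(\tau,w)-Y_*(\tau_l,w')}{z(\tau)-z(\tau_l)} .
\end{equation}
Terms independent of $w$, or of $w'$, do not contribute to $\Psi$. Modulo such terms, \eqref{far} is
\begin{equation}\label{far2}
\delta^2\Re(s_lww')+O(\delta^3).
\end{equation}

\begin{lem}\label{perturb}
We have $\|(\Psi-\Psi_0)[\eta]\|_2\lesssim\delta^2\|\eta\|_1$. If in addition $\eta(\tau+\pi/N,a)=-\eta(\tau,a)$, then
\[
\|\langle\Psi[\eta]\rangle\|_2\lesssim\delta^3\|\eta\|_1 .
\]
\end{lem}

\begin{proof}
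The term $l=0$ of $\Psi[\eta]$ is $-2\sum_{m}\big(T_W[(DW\eta)_m]\big)_m$, where
\[
W(\tau,a)=e^{-iN\tau}Y_*(\tau,e^{iN\tau}a)=\rho\,a+\delta^2e^{-2iN\tau}\,\overline{Sa}+O(\delta^3).
\]
The remainder is bounded in every norm $\|\cdot\|_k$. The first estimate follows from Lemma \ref{analytic} with $k=2$ and from \eqref{far2}.

Under the shift $\tau\mapsto\tau+\pi/N$ at fixed $a$ and $a'$, both $W$ and the kernels \eqref{far2} change by $O(\delta^3)$. So $\Psi$ commutes with this shift up to an operator of norm $O(\delta^3)$. Averaging in $\tau$ gives the second estimate.
\end{proof}

By \eqref{boundary}, the boundary value of $\Psi[\nabla^\perp h]$ is $\cH h+\cK h$, where
\begin{equation}\label{K}
\cK h(\tau,\theta)=-\frac1\pi\sum_{l=0}^{p-1}\int_\T G_l\big(\tau,e^{i(\theta+N\tau)},e^{i(\theta'+N\tau_l)}\big)\,\pa_\theta h(\tau_l,\theta')\,d\theta' .
\end{equation}
Here $G_l(\tau,w,w')$ is defined for $|w|=|w'|=1$. It is given by \eqref{far} for $l\ge1$, and by
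\[
\log\left|\frac{Y_*(\tau,w)-Y_*(\tau,w')}{w-w'}\right|
\]
for $l=0$. In both cases we delete the Fourier modes that are independent of $w$ or of $w'$.

\begin{lem}\label{kernels}
In every $C^m$ norm we have $G_l=\delta^2\Re(s_lww')+O(\delta^3)$. Moreover, up to an error $O(\delta^5)$, the Fourier series of $G_l$ contains no monomial $(w/w')^j$ with $|j|\ge2$.
\end{lem}

\begin{proof}
Let $l=0$. On the unit circle, $(\bar w-\bar w')/(w-w')=-\overline{ww'}$. By \eqref{shape}, the quotient inside the logarithm is $\rho(1+y)$, where $y=-\delta^2\overline{Sww'}+O(\delta^3)$. Hence
\[
\log(1+y)=y-\tfrac12\delta^4\,\overline{Sww'}^{\,2}+O(\delta^5).
\]
The function $y$ is a divided difference. The divided difference of $w^k$ is homogeneous of degree $k-1$, and it is constant for $k=1$. So $y$ contains no monomial $(w/w')^j$ with $j\neq0$. Both claims follow.

For $l\ge1$, the first claim is \eqref{far2}. For the second, we expand $\log(1+\delta x_l)$ to fourth order. The linear term has no mixed monomials. In the quadratic term we may replace $Y_*$ by $\rho w+\delta^2\overline{Sw}$, with an error $O(\delta^5)$. The only mixed monomials are then $w^{\pm1}(w')^{\pm1}$. In the cubic and quartic terms we may replace $Y_*$ by $w$, and then only nonnegative powers occur.
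\end{proof}

We accordingly write $\nu\cK=\cK_0+\cK_1$, where both operators have the form \eqref{K}. The kernels of $\cK_0$ are $\Re(s_lww')$, and those of $\cK_1$ are $O(\delta)$. The operator $\cK_0$ is bounded uniformly in $N$ and vanishes on the modes $|j|\ge2$.

\subsection{The boundary equation}

On functions with zero mean in $\theta$, we consider
\[
\cB=\pa_\tau-\nu(\cH+\cK)=\cD-\kappa\cH-\cK_0-\cK_1,\qquad \cD=\pa_\tau-N\cH .
\]
The operator $\cD$ multiplies $e^{i(n\tau+j\theta)}$ by $i(n-N\sgn j)$. Let $\Pi$ be the projection on the \emph{resonant modes}, namely those with $|j|\ge2$ and $n=N\sgn j$. If $f_{\ge2}$ denotes the part of $f$ with $|j|\ge2$, then
\[
\Pi f=e^{N\tau\cH}\big\langle e^{-N\tau\cH}f_{\ge2}\big\rangle,\qquad e^{N\tau\cH}=\cos(N\tau)+\sin(N\tau)\cH .
\]
Hence $\Pi$ is bounded uniformly in $N$.

The modes $j=\pm1$ are the functions $h_b=\Im\big(b(\tau)\,\overline{e^{iN\tau}a}\big)$, and $\nabla^\perp h_b=e^{-iN\tau}b$. We have $\cD h_b=h_{b'}$ and $\cK_0h_b=\sum_l\Re\big(s_l\,b(\tau_l)\,e^{iN\tau}a\big)$. By \eqref{Psl},
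\begin{equation}\label{modeone}
(\cD-\cK_0)h_b=h_{\cP b}.
\end{equation}
The function $h_b$ is odd when $b$ is reversible, and even when $b$ is anti-reversible.

The operator $\cK_1$ has size $\delta$, which is much larger than the gap $\kappa\simeq\delta^2$. The next lemma shows that its effect on the resonant modes is nevertheless only of size $\delta^3$.

\begin{lem}\label{corrector}
There are linear operators $\mathcal T$ and $\mathcal E$ on the range of $\Pi$ such that
\[
\cK_1h=\cD\mathcal Th+\mathcal Eh,\qquad \|\mathcal Th\|_2+\|\mathcal Eh\|_2\lesssim\delta^3\|h\|_2 .
\]
The operator $\mathcal T$ preserves parity.
\end{lem}

\begin{proof}
Let $\mathcal Eh$ be the Fourier projection of $\cK_1h$ on $\ker\cD$, and let $\mathcal Th=\cD^{-1}(\cK_1h-\mathcal Eh)$, computed mode by mode. Both $\cK_1$ and $\cD$ reverse parity, so $\mathcal T$ preserves it.

Write $h=\sum_{|j'|\ge2}\hat h_{j'}e^{i(N\sgn(j')\tau+j'\theta)}$, and put $j^\flat=j-\sgn j$. Consider the monomial $e^{im\tau}w^j(w')^{-j'}$ in one of the kernels of $\cK_1$. By Lemma \ref{kernels}, its coefficient is at most
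\[
C\epsilon\,(1+|m|)^{-3}|j|^{-5}|j'|^{-3},\qquad
\epsilon=\begin{cases}\delta^3&\text{if }j=j',\\ \delta&\text{if }j\ne j'.\end{cases}
\]
It contributes to $\cK_1h$ a multiple of $e^{i(n\tau+j\theta)}$, where $n=m+Nj-N(j')^\flat$. The size of this contribution is $2|j'\hat h_{j'}|$ times that of the coefficient. The corresponding divisor is
\[
d=n-N\sgn j=m+N\big(j^\flat-(j')^\flat\big).
\]
If $j\neq j'$, then $j^\flat\neq(j')^\flat$, because $|j'|\ge2$. In that case $|d|+|m|\ge N$. So in all cases
\[
\frac{\epsilon}{\max(1,|d|)}\lesssim\delta^3(1+|m|).
\]
We now sum over $m$, $j$ and $j'$, using $|\hat h_{j'}|\le\|h\|_2$ and $\|e^{ij\theta}\|_2\lesssim|j|^3$.
\end{proof}

\begin{lem}\label{bdryinverse}
Let $f$ be an even function on $\T\times\pa\D$ with zero mean in $\theta$. There are $c\in\R$ and an odd function $h=h^{\rm res}+h^\sharp$, depending linearly on $f$, such that $h^{\rm res}=\Pi h^{\rm res}$ and
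\[
\|\cB h+h_{ic}-f\|_2\lesssim\delta\|f\|_2,\qquad
N^{-1}\|h^{\rm res}\|_2+\|h^\sharp\|_2+|c|\lesssim\|f\|_2 .
\]
\end{lem}

\begin{proof}
Normalize $\|f\|_2=1$. Write $f=h_\varphi+\Pi f+\tilde f$, where $h_\varphi$ contains the modes $j=\pm1$. We treat the three parts in turn, and we use that $\kappa\cH+\cK_1$ has norm $O(\delta)$.

By Lemma \ref{speed} we can solve $\cP b+ic=\varphi$. Then \eqref{modeone} gives $\cB h_b+h_{ic}=h_\varphi+O(\delta)$.

Next, set $\tilde h=e^{N\tau\cH}\int_0^\tau e^{-Ns\cH}\tilde f(s)\,ds$. This function is periodic because $\Pi\tilde f=0$. It is odd and bounded, and it satisfies $\cD\tilde h=\tilde f$ and $\cK_0\tilde h=0$. Hence $\cB\tilde h=\tilde f+O(\delta)$.

Finally, set $h^{\rm res}=\kappa^{-1}\cH\Pi f$. It has size $O(\delta^{-2})$ by \eqref{kappa}. This is where the assumption $S\not\equiv0$ is used. We have $\cD h^{\rm res}=\cK_0h^{\rm res}=0$ and $\cH^2=-1$. Lemma \ref{corrector} gives
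\[
\cB(h^{\rm res}+\mathcal Th^{\rm res})=\Pi f-\mathcal Eh^{\rm res}-(\kappa\cH+\cK_0+\cK_1)\mathcal Th^{\rm res}=\Pi f+O(\delta).
\]
We take $h^\sharp=h_b+\tilde h+\mathcal Th^{\rm res}$.
\end{proof}

\subsection{The interior equation and proof of Proposition \ref{inverse}}

We introduce the model operator
\[
\cL^\circ(\eta,\beta,c)=\pa_\tau\eta-\nu\nabla^\perp\Psi[\eta]+\nabla\beta+\nabla^\perp h_{ic} .
\]
By \eqref{shape}, $\|DZ_*-e^{iN\tau}\|_1\lesssim\delta^2$. Together with \eqref{lin}, \eqref{residual} and \eqref{shift}, this gives
\begin{equation}\label{model}
\big\|\cL(DZ_*\eta,\beta,c)-DZ_*\,\cL^\circ(\eta,\beta,c)\big\|_1\lesssim\delta^3\|\eta\|_1+\delta^2\big(\|\beta\|_2+|c|\big).
\end{equation}
Let $f\in\mathcal Y$ with $\|f\|_1=1$. We shall construct $(\eta,\beta,c)$, linearly in $f$ and with the required symmetries, such that
\begin{equation}\label{goal}
\|\cL^\circ(\eta,\beta,c)-f\|_1\lesssim\delta,\qquad \|\eta\|_1\lesssim N,\qquad \|\beta\|_2+|c|\lesssim1 .
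\end{equation}
Write $f=\nabla f_1+\nabla^\perp f_2$, where $f_1$ is odd and vanishes on $\pa\D$, and $f_2$ is even with zero mean on $\pa\D$. Below, $\pa_\tau^{-1}$ denotes the primitive with zero mean.

\smallskip
\textsc{Step I. The gradient part.} Put $\beta=\langle f_1\rangle$ and $g_1=\pa_\tau^{-1}(f_1-\beta)$. By \eqref{Psi0},
\[
f-\cL^\circ(\nabla g_1,\beta,0)=\nabla^\perp(F-2\nu g_1),\qquad F=f_2+\nu(\Psi-\Psi_0)[\nabla g_1].
\]
Lemma \ref{perturb} gives $\|F\|_2\lesssim1$. The large term $2\nu g_1$ vanishes on $\pa\D$ and has zero mean in $\tau$.

\smallskip
\textsc{Step II. The boundary part.} We apply Lemma \ref{bdryinverse} to the boundary values of $F$, and we obtain $h$ and $c$. Let $Q$ be the operator that subtracts from a function the harmonic extension of its boundary values. Then
\[
f-\cL^\circ(\nabla g_1+\nabla^\perp h,\beta,c)=\nabla^\perp F_1+O(\delta),\qquad
F_1=Q\big(F+\nu\Psi[\nabla^\perp h]\big)-2\nu g_1,
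\]
with the error measured in $\|\cdot\|_1$. The function $F_1$ is even and vanishes on $\pa\D$. Since $Q\Psi_0[\nabla^\perp h]=0$, Lemma \ref{perturb} gives $\|F_1\|_2\lesssim N$.

The mean of $F_1$ is smaller. The contributions of $F$ and $h^\sharp$ are $O(1)$, and $\langle g_1\rangle=0$. Moreover $h^{\rm res}(\tau+\pi/N)=-h^{\rm res}(\tau)$, so the second part of Lemma \ref{perturb} applies to $\nabla^\perp h^{\rm res}$. We get
\[
\|\langle F_1\rangle\|_2\lesssim1+\nu\,\delta^3N\lesssim\delta^{-1}.
\]

\smallskip
\textsc{Step III. The interior part.} Put $\chi=\pa_\tau^{-1}(F_1-\langle F_1\rangle)$ and $g_2=\langle F_1\rangle/(2\nu)$. Then $\|\chi\|_2\lesssim N$ and $\|g_2\|_2\lesssim\delta$. The time-independent displacement $\nabla g_2$ is the change in the distribution of vorticity that keeps all the particles periodic. By \eqref{boundary}, \eqref{Psi0} and Lemma \ref{perturb},
\[
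\cL^\circ(\nabla g_2+\nabla^\perp\chi,0,0)=\nabla^\perp\big(F_1-\nu(\Psi-\Psi_0)[\nabla g_2]\big)=\nabla^\perp F_1+O(\delta).
\]
Thus \eqref{goal} holds for the reversible field $\eta=\nabla(g_1+g_2)+\nabla^\perp(\chi+h)$.

\smallskip
\textsc{Step IV. Conclusion.} Given $f\in\mathcal Y$, we apply this construction to $(DZ_*)^{-1}f$ and set $\cG_0f=(DZ_*\eta,\beta,c)$. By \eqref{model} and \eqref{goal}, the operator $\cL\cG_0-I$ has norm $O(\delta)$ on $\mathcal Y$. The definition of $\cL$ and \eqref{quadratic} then give $\|\pa_\tau(DZ_*\eta)\|_1\lesssim N^2\|f\|_1$. So $\cG_0:\mathcal Y\to\mathcal X$ has norm $O(N)$. The operator
\[
\cG=\cG_0\sum_{n\ge0}(I-\cL\cG_0)^n
\]
has the stated properties. \qed

\section{Solution of the nonlinear equation}\label{s6}

We now prove Theorem \ref{thm1}. We look for a solution of \eqref{main} of the form $(Z_*+\xi,\beta,c_*+c)$. The equation becomes $\cL(\xi,\beta,c)=\mathcal N(\xi)$, where
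\[
\mathcal N(\xi)=\cU_R(Z_*+\xi)-d\cU(Z_*)\xi-\pa_\tau Z_*-ic_* .
\]
It suffices to find a fixed point of $\Phi(\xi,\beta,c)=\cG\mathcal N(\xi)$. We work in the set
\[
\mathcal S=\big\{(\xi,\beta,c)\in\mathcal X:\ \|(\xi,\beta,c)\|_{\mathcal X}\le N^{-3},\ \ \Lip\big(\pa_\tau(Z_*+\xi)\big)\le R\big\}.
\]
This set is convex, and it contains $0$ when $R$ is large. By the Arzel\`a--Ascoli theorem it is compact for uniform convergence. For large $N$, all the maps $Z_*+\xi$ arising from it are admissible.

\paragraph{Invariance of $\mathcal S$.} By \eqref{residual}, \eqref{quadratic} and Lemma \ref{limit}, we have on $\mathcal S$
\[
\|\mathcal N(\xi)\|_1\le CN^{-5}+\epsilon_N(R).
\]
Let $(\tilde\xi,\tilde\beta,\tilde c)=\Phi(\xi,\beta,c)$. Proposition \ref{inverse} gives
\[
\|(\tilde\xi,\tilde\beta,\tilde c)\|_{\mathcal X}\le CN^{-4}+CN\epsilon_N(R)\le N^{-3},
\]
if we first take $N$ large and then $R$ large. Next, the identity $\cL\cG=I$ reads
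\[
\pa_\tau(Z_*+\tilde\xi)=\cU_R(Z_*+\xi)+d\cU(Z_*)(\tilde\xi-\xi)-e^{iN\tau}\nabla\tilde\beta-i(c_*+\tilde c).
\]
The maps $Z_*$, $\xi$ and $\tilde\xi$ are Lipschitz in $\tau$ with values in $C^{1,\alpha}(\overline\D)$, with constant $C_N$. By Lemmas \ref{analytic} and \ref{limit}, the right side is Lipschitz in $\tau$ with constant $C_N$. Hence $\Phi(\mathcal S)\subset\mathcal S$ as soon as $R\ge C_N$.

\paragraph{Continuity of $\Phi$.} Suppose that $\xi_n\to\xi$ uniformly within $\mathcal S$. By interpolation, the convergence holds in $C^1(\T\times\overline\D)$. By \eqref{chord} and dominated convergence, $\mathcal N(\xi_n)\to\mathcal N(\xi)$ pointwise. These functions are bounded in $\mathcal C^1$ and uniformly Lipschitz in $\tau$. So they converge in the norm $\|\cdot\|_1$ built with the exponent $\alpha/2$. For large $N$, Proposition \ref{inverse} also holds with that exponent, and with the same operator $\cG$. Thus $\Phi$ is continuous on $\mathcal S$.

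\paragraph{Conclusion.} Schauder's theorem gives a solution of \eqref{main} with $Z=Z_*+\xi$. By Lemma \ref{reduction}, the field $u$ moves rigidly under the Euler equations. It belongs to $L^2(\R^3)$, and it is Lipschitz by Lemma \ref{limit}.

The bound $\|Z-Z^\circ\|_1\lesssim1/N$ follows from \eqref{shape}. The derivative $\pa_\tau Z$ is Lipschitz, and $DZ$ is $C^\alpha$ in $a$ and Lipschitz in $\tau$. So $X$ is a $C^{1,\alpha}$ embedding. The linear homotopy from $Z(\tau,0)$ to $\sqrt Nz(\tau)$ keeps the strands disjoint, and therefore the core $X(\Lambda\times\{0\})$ is isotopic to $L_q(z)$.

By \eqref{shift} and $\|\xi\|_1\le N^{-3}$, we have $\det DZ=1+O(N^{-2})$. Formula \eqref{omega2} then shows that $\omega$ is $C^\alpha$ in the tube, with $|\omega-2N\bt|\lesssim1/N$ for large $R$. The vortex lines are the closed filaments. They are streamlines of $u-V$ by \eqref{rel}, since $\beta=0$ and $u_3$ is small. Theorem \ref{thm1} is proved. \qed

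\section{Non-degenerate choreographies}\label{s7}

It remains to supply choreographies to which Theorem \ref{thm1} applies.

\subsection{Rotating polygons}

The computation below is a form of the classical stability analysis of vortex polygons \cite{Havelock,Thomson}.

\begin{lem}\label{polygon}
For every $p\ge2$, the map $z(\tau)=\sqrt{(p-1)/2}\;e^{i\tau}$ is a non-degenerate choreography, with strain $S=\frac{5-p}6e^{-2i\tau}$.
\end{lem}

\begin{proof}
Let $\varsigma=e^{2\pi i/p}$. For $n\equiv k$ modulo $p$ with $0\le k<p$, we have the elementary sums
\[
\sum_{l=1}^{p-1}\frac1{1-\varsigma^l}=\frac{p-1}2,\qquad
\sum_{l=1}^{p-1}\frac1{(1-\varsigma^l)^2}=\frac{(p-1)(5-p)}{12},\qquad
\sum_{l=1}^{p-1}\frac{\varsigma^{nl}}{|1-\varsigma^l|^2}=\frac{p^2-1}{12}-\frac{k(p-k)}2 .
\]
The first gives \eqref{chor}, and the second gives $S$. A reversible function has the form $b=e^{i\tau}\sum_nb_ne^{in\tau}$ with real $b_n$. Using the last two sums, we find
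\[
\cP b=ie^{i\tau}\sum_n\big((n+1)b_n+\mu_nb_{-n}\big)e^{in\tau},\qquad \mu_n=\mu_{-n}=1-\frac{k(p-k)}{p-1}.
\]
Suppose that $\cP b=0$. For $n\ge2$, the system for $(b_n,b_{-n})$ has determinant $1-n^2-\mu_n^2<0$, so both coefficients vanish. Since $\mu_0=1$ and $\mu_1=0$, we also get $b_0=b_1=0$. Hence $b$ is the real constant $b_{-1}$.
\end{proof}

\subsection{Splitting each vortex into a pair}

Replacing a point vortex by a tight cluster is a known way of producing new orbits, see \cite{Gebhard,Khanin}. We need a version that preserves non-degeneracy.

\begin{lem}\label{cable}
Let $z$ be a non-degenerate choreography of $p$ vortices. For every large $M\equiv1$ modulo $2p$, there is a non-degenerate choreography $\tilde z$ of $2p$ vortices, with nowhere vanishing strain, such that $\tilde z(\tau/2)=x(\tau)+\zeta(\tau)$. Here $x$ is $2\pi$-periodic, $\zeta(\tau+2\pi)=-\zeta(\tau)$, and uniformly in $\tau$
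\[
x=z+O(1/M),\qquad \zeta=(2M)^{-1/2}e^{iM\tau/2}\big(1+O(1/M)\big).
\]
\end{lem}

\begin{proof}
We look for a reversible $4\pi$-periodic solution $y=x+\zeta$ of
\begin{equation}\label{double}
y'+ic=\frac i2\sum_{l=1}^{2p-1}\frac1{\overline{y(\tau)-y(\tau_l)}},\qquad c\in\R .
\end{equation}
Integration over a period shows that every solution has $c=0$. Then $\tilde z(\tau)=y(2\tau)$ is a choreography of $2p$ vortices.

Let $F(x)$ be the right side of the differential equation in \eqref{chor}, and let $S_x$ be the strain, both computed with $x$ in place of $z$. We separate the periodic and antiperiodic parts of \eqref{double}:
\[
x'+ic=F(x)+O(|\zeta|^2),\qquad \zeta'=\frac i{4\bar\zeta}-i\,\overline{S_x\zeta}+\mathcal C_3+O(|\zeta|^5).
\]
Here $|\zeta|$ stands for the maximum over the times $\tau_l$, and $\mathcal C_3$ is a homogeneous cubic polynomial in the numbers $\overline{\zeta(\tau_l)}$. We substitute
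\[
\zeta=(2M)^{-1/2}\exp\big(U/M+i(M\tau/2+\vartheta)\big),\qquad A=-i\,\overline{S_x}\,e^{-i(M\tau+2\vartheta)},
\]
where $U$ is even, $\vartheta$ is odd, and both are real and $2\pi$-periodic.

We write ``osc'' for a finite sum of terms $e^{ikM\tau}g$, where $k\neq0$ and $g$ is a smooth function, independent of $M$, of the unknowns at the times $\tau_l$. The remainders $O(1/M)$ below are bounded together with their derivatives in the unknowns, for $x$ near $z$ and bounded $U$. The system becomes
\[
x'+ic=F(x)+O(1/M),\qquad U'=M\Re A+{\rm osc}+O(1/M),\qquad \vartheta'=-U+\Im A+O(1/M),
\]
and the terms ``osc'' do not involve $U$. We have $(\Im A)'=-(M+2\vartheta')\Re A+{\rm osc}+O(1/M)$. Hence the even function $W=U+\Im A$ satisfies
\[
\vartheta'=-W+2\Im A+O(1/M),\qquad W'=2W\Re A-2\Im(A^2)+{\rm osc}+O(1/M).
\]
All the terms containing $A$ are now of type ``osc''.

This is a system of ordinary differential equations for the values of $(x,W,\vartheta)$ at the times $\tau_0,\dots,\tau_{p-1}$. We remove each term $e^{ikM\tau}g$ by the averaging substitution, which subtracts $e^{ikM\tau}g/(ikM)$ from the corresponding unknown. This change of variables is $O(1/M)$-close to the identity. It commutes with the shift $\tau\mapsto\tau_1$, with the reversal, and with translations of $x$. In the new unknowns the system is
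\[
\big(x'+ic-F(x),\ W',\ \vartheta'+W\big)=O(1/M).
\]
We impose $\langle x\rangle=\langle z\rangle$. At $(x,c,W,\vartheta)=(z,0,0,0)$, the derivative of the left side is an isomorphism from $C^1$ functions to continuous functions with the appropriate symmetries. For $(x,c)$ this is Lemma \ref{speed}. For $(W,\vartheta)$ it holds because $W$ is even and $\vartheta$ is odd.

The contraction principle now gives a solution at distance $O(1/M)$, and the derivative at this solution is still injective. Undoing the changes of variables, we see that the reversible kernel of the linearized equation at $\tilde z$ consists of the real translations. Finally, the strain of $\tilde z$ is $(2\zeta)^{-2}+O(1)$, which does not vanish for large $M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Reflections of $\R^3$ map rigid vortices to rigid vortices, so we need not distinguish a link from its mirror image. For the polygon of Lemma \ref{polygon}, $L_q(z)$ is the torus link $T(p,q)$. If $p\neq5$, Theorem \ref{thm1} applies. If $p=5$ and $q\neq5$, we use that $T(p,q)$ is isotopic to $T(q,p)$. This proves (i).

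For (ii), write $L=T(p,q)$ with $p$ and $q$ coprime and $q$ odd. Start from the polygon with $p$ vertices and apply Lemma \ref{cable} $n$ times. No condition on the strain of the polygon is needed for this. Since $q$ is coprime to $2^np$, the closed braid is a knot at every stage.

At each stage, the new knot is a closed two-strand braid in a thin tubular neighborhood of a copy of the previous knot. It makes $Mq$ half-turns relative to the frame $(\bn,\be)$. So it is a $(2,m)$-cable of the previous knot, with $|m|\to\infty$ as $M\to\infty$. The genus tends to infinity with $|m|$, so infinitely many types occur. A two-strand cable of a nontrivial knot is a satellite knot, and torus knots are not satellites \cite{BZ}. The last choreography is non-degenerate and has non-zero strain, and Theorem \ref{thm1} completes the proof. \qed

\end{document}
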